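\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\newtheorem{prob}[defn]{Problem}
\numberwithin{equation}{section}

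\begin{document}

\title[A universal inheritance principle]{A universal inheritance principle for diophantine approximation on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a property of a point of $\R^n$ parametric if it depends only on the associated successive minima functions, taken up to bounded factors. We prove that every parametric property of almost all points of $\R^n$ holds for almost all points of every smooth nondegenerate submanifold. This establishes Kleinbock's meta-conjecture for all such properties; the Khintchine and Groshev theorems on these manifolds are special cases. Close to the top dimension, Hausdorff null sets are inherited as well and Hausdorff codimension is preserved exactly, so the variational principle of parametric geometry of numbers extends to manifolds in this range. The main tools are an effective equidistribution theorem for curves, which we prove in every dimension, and the smoothing property of the X-ray transform.
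\end{abstract}
\maketitle
\tableofcontents

\section{Parametric properties and nondegenerate manifolds}

\subsection{Dirichlet's theorem and successive minima}
Fix $n\ge2$ and put $N=n+1$. Vectors are columns and $|\cdot|$ is the supremum norm. For a function $\psi$ on $\R_{>0}$ that decreases to zero, let $\mathcal S_n(\psi)$ and $\mathcal A_n(\psi)$ be the sets of $y\in\R^n$ for which, respectively,
$$
|qy-p|<\psi(q)\quad(q\in\N,\ p\in\Z^n),\qquad |q\cdot y-p|<\psi(|q|)\quad(0\ne q\in\Z^n,\ p\in\Z)
$$
has infinitely many solutions. By Dirichlet's theorem these sets are all of $\R^n$ for $\psi(q)=q^{-1/n}$ and $\psi(q)=q^{-n}$ respectively. The theorems of Khintchine and Groshev give their Lebesgue measure for every $\psi$.

Both sets describe features of the lattices
$$
\Lambda_t(y):=g_tu(y)\Z^N,\qquad g_t:=\begin{pmatrix}2^{t/N}I_n&0\\0&2^{-nt/N}\end{pmatrix},\quad u(y):=\begin{pmatrix}I_n&-y\\0&1\end{pmatrix}.
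$$
For a lattice $\Lambda$ with successive minima $\lambda_1\le\dots\le\lambda_N$, write
$$
L(\Lambda):=(\log_2\lambda_1,\dots,\log_2\lambda_N),\qquad L_y(t):=L(\Lambda_t(y)).
$$
The function $L_y(t)$ is continuous in $y$ and $1$-Lipschitz in $t$. Up to normalization it is the combined graph of Schmidt and Summerer \cite{SS13}. Parametric geometry of numbers studies this graph modulo bounded functions \cite{SS13,Roy15,DFSU24}.

\begin{defn}
Points $y,y'\in\R^n$ are \emph{equivalent}, written $y\sim y'$, if $L_y-L_{y'}$ is bounded on $[0,\infty)$. A set $\cP\subseteq\R^n$, or the property of belonging to it, is \emph{parametric} if $\cP$ is a union of equivalence classes.
\end{defn}

Bad approximability and singularity are parametric. So is any joint condition on the ordinary and uniform exponents of approximation by rational points, lines, and so on up to hyperplanes. Put $\psi_C(q):=C\psi(q/C)$. Comparing first minima at $2^t=q/\psi(q)$ shows that
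\begin{equation}\label{Sandwich}
\bigcap_{C>0}\mathcal S_n(\psi_C)\quad\text{and}\quad\bigcup_{C>0}\mathcal S_n(\psi_C)
\end{equation}
are parametric. By duality the same holds with $\mathcal A_n$ in place of $\mathcal S_n$. Finally, $y\sim y+z$ for $z\in\Q^n$, so a measurable parametric set is either null or full.

\subsection{Nondegenerate manifolds}
A $C^\infty$ submanifold $\cM\subseteq\R^n$ of dimension $d\ge1$ is \emph{nondegenerate} if, at each point, the partial derivatives of all positive orders of a local parametrization span $\R^n$.

Kleinbock and Margulis \cite{KM98} proved Sprind\v{z}uk's conjecture that such manifolds are extremal. Groshev's theorem was carried over to them in \cite{BKM01,Ber02,BBKM02}. Khintchine's theorem took two more decades. Its divergence half is due to Beresnevich \cite{Ber12} for analytic manifolds and to Beresnevich and Datta \cite{BD25} in general, and its convergence half to Beresnevich and Yang \cite{BY23}. Each of these results treats one property. The expectation behind them all was recorded by Kleinbock \cite{Kle02} as a meta-conjecture:
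\begin{quote}
\emph{``Any'' Diophantine property of vectors in an ambient space (e.g.\ $\R^n$) which holds for almost all points in this space should hold for generic points on a nondegenerate smooth submanifold $M$ of the space.}
\end{quote}
The word ``any'' needs some restriction, since almost every point lies outside all rational projective images of a given proper submanifold. Our first theorem shows that it is enough to restrict to parametric properties.

\begin{thm}\label{Main}
Let $\cM\subseteq\R^n$ be nondegenerate. Every parametric property that holds for almost all points of $\R^n$ holds for almost all points of $\cM$.
\end{thm}

Equivalently, if $E\subseteq\R^n$ is any set of positive Lebesgue measure, then almost every point of $\cM$ is equivalent to a point of $E$. Applied to the sets \eqref{Sandwich} and their duals, the theorem gives both halves of the Khintchine and Groshev theorems on $\cM$.

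\begin{rem}
No description of the property is needed. It need not be a limsup condition, and it may couple all the minima at infinitely many scales. Weighted, multiplicative and inhomogeneous problems are not covered. Nor are those that depend on exact constants, such as the improvability of Dirichlet's theorem \cite{Sha09}.
\end{rem}

\subsection{Comparison with affine subspaces}
Huang \cite{Hua24} proved that an affine subspace is of Khintchine type if its defining matrix has diophantine exponent less than $n$. He also asked whether the Khintchine and Groshev theories agree on all objects of interest. By Theorem \ref{Main}, on a nondegenerate manifold \emph{all} parametric theories agree with those of $\R^n$.

This is strictly stronger than being of Khintchine type. Consider the line $\{(x,\sqrt2x,\sqrt2)\}\subset\R^3$. Its matrix has exponent $1$, so Huang's theorem applies. For $y$ on this line, $(y,1)$ is an eigenvector of the integer map $J(a,b,c,e)=(b,2a,2e,c)$. Hence the conjugates of $J$ by $g_tu(y)$ are bounded for $t\ge0$. Since $J^2=2$, no nonzero integer vector is an eigenvector of $J$, and so $\lambda_2\asymp\lambda_1$ along the whole trajectory. This parametric property fails almost everywhere in $\R^3$. The example is an instance of the number field obstruction of Shah and Yang \cite{SY24}.

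\section{Jarn\'ik type theorems}

\subsection{Inheritance of Hausdorff measure}
Theorem \ref{Main} will be deduced from the case $\delta=0$ of the next result.

\begin{thm}\label{Hausdorff}
There is $\delta_n>0$, depending only on $n$, with the following property. Let $\cM\subseteq\R^n$ be nondegenerate of dimension $d$, let $\cP$ be a parametric Borel set, and let $0\le\delta\le\delta_n$.
\begin{enumerate}[(a)]
\item If $\cH^{n-\delta}(\cP)=0$, then $\cH^{d-\delta}(\cP\cap\cM)=0$.
\item If $\cH^{n-\delta}(\cP)>0$, then $\dim(\cP\cap\cM)\ge d-\delta$.
\end{enumerate}
\end{thm}

Some bound on $\delta$ is necessary: (a) fails with $\delta=1$ for $\cP=\Q^2$ and the parabola. Applying (a) to the unions in \eqref{Sandwich}, and using the Hausdorff--Cantelli lemma in $\R^n$, we obtain the following.

\begin{cor}
For $0\le\delta\le\delta_n$ we have
\begin{align*}
\cH^{d-\delta}(\mathcal S_n(\psi)\cap\cM)&=0\quad\text{if }\ \textstyle\sum q^{\delta}\psi(q)^{n-\delta}<\infty,\\
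\cH^{d-\delta}(\mathcal A_n(\psi)\cap\cM)&=0\quad\text{if }\ \textstyle\sum q^{n-1+\delta}\psi(q)^{1-\delta}<\infty.
\end{align*}
\end{cor}

The first statement is known in an explicit range of $\delta$ \cite{BY23}. The second is the convergence half of the generalized Baker--Schmidt problem in our range. That problem was treated for planar curves in \cite{Hua18} and for a class of hypersurfaces in \cite{HSS21}.

\subsection{Hausdorff dimension}
The two parts of Theorem \ref{Hausdorff} combine into an exact formula.

\begin{cor}\label{Dimension}
If $\cP$ is a parametric Borel set with $\dim\cP>n-\delta_n$, then
$$
\dim(\cP\cap\cM)=\dim\cP-(n-d).
$$
\end{cor}

The variational principle of Das, Fishman, Simmons and Urba\'nski \cite{DFSU24} computes $\dim\cP$ from the combined graphs that occur in $\cP$. Corollary \ref{Dimension} therefore extends that principle to all nondegenerate manifolds, for sets of small codimension. For the badly approximable points it recovers the unweighted case of \cite{Ber15}. It also shows that every equivalence class of dimension greater than $n-\delta_n$ meets every nondegenerate manifold.

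The proof of Theorem \ref{Hausdorff} runs as follows. Combined graphs, read with a large bounded error, have very small entropy. Hence the optimal covers and Frostman measures for $\cP$ can be assembled, at each scale, from copies of a few model pieces under $\mathrm{SL}_N(\Z)$. Pulled back to a model, the tangent lines of $\cM$ are equidistributed (\S\ref{Equi}), and the fine detail of the model has almost no effect on its integrals over most lines. It follows that $\cM$ meets $\cP$ as its typical translates do (\S\ref{Approx}).

\section{Effective equidistribution of curves}\label{Equi}

\subsection{Main equidistribution result}
Let $G=\mathrm{SL}_N(\R)$, with Lie algebra $\fg$ of dimension $m$, and let $\Gamma=\mathrm{SL}_N(\Z)$. The space $X=G/\Gamma$ of unimodular lattices carries the Haar probability measure $\mu_X$, compatible with a Haar measure $\mu_G$. We give it a metric induced by a right invariant Riemannian metric on $G$. The norm $\|\cdot\|_\Lip$ is the supremum plus the Lipschitz constant. We use the Euclidean norm on matrices and put $G_A:=\{g\in G:\|g\|\le A\}$. The letter $c$ denotes positive constants that may change from line to line. These, and exponents written $O(1)$, depend only on $n$ unless stated otherwise.

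\begin{thm}\label{EE}
Let $f:[0,1]\to\R^n$ be smooth, with $\det(f',\dots,f^{(n)})$ nowhere zero. For every interval $I\subseteq[0,1]$, every $t\ge0$ and every bounded Lipschitz function $\phi$ on $X$,
$$
\int_I\phi\big(\Lambda_t(f(x))\big)\,dx=|I|\int_X\phi\,d\mu_X+O\big(2^{-ct}\|\phi\|_\Lip\big).
$$
The implied constant depends only on $n$, on bounds for $f$ and finitely many of its derivatives, and on a lower bound for the absolute value of the determinant.
\end{thm}

Without a rate this goes back to Shah \cite{Sha09}, and the case $n=2$ is due to Yang \cite{Yan25}. We need all $n$, so we give a proof. Like the proofs in \cite{LMW,Yan25,BHZ26}, it combines a spectral gap with an iterated geometric gain. Here the iteration runs backwards in time on a set of exceptional lattices, and the gain comes from an elementary incidence bound.

We use four standard facts.
\begin{enumerate}[(F1)]
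\item (Remez inequality.) If $P\ne0$ is a polynomial on a cube $B$, then $|P|\le\eta\sup_B|P|$ on a set of measure $\ll\eta^c|B|$.
\item (\cite[Theorem 5.2]{KM98}.) Let $h$ be a polynomial map into $\mathrm{GL}_l(\R)$ and $B$ a cube. Suppose that $\sup_B\operatorname{covol}(h(x)W)\ge1$ for every nonzero primitive subgroup $W\le\Z^l$. Then $\lambda_1(h(x)\Z^l)<\eta$ on a subset of $B$ of measure $\ll\eta^c|B|$.
\item (Exponential mixing, see \cite{KM96}.) If $\int\phi\,d\mu_X=0$, then $\langle\phi\circ g,\phi\rangle\ll\|g\|^{-c}\|\phi\|_\Lip^2$.
\item (Reduction theory.) Every $\Lambda\in X$ equals $ka\Z^N$, with $k$ in a fixed compact set and $a$ diagonal with entries $\asymp\lambda_i(\Lambda)$. The map $G_A\to X$ is at most $A^{O(1)}$ to one.
\end{enumerate}
In (F1) and (F2) the constants depend only on the dimensions and the degree.

\subsection{Some preliminary lemmata}
The first lemma is a variant of Shah's basic lemma \cite{Sha09}.

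\begin{lem}\label{Expansion}
Let $V$ be a finite dimensional representation of $G$ without nonzero fixed vectors, and let $f$ be as in Theorem \ref{EE}. For sufficiently short intervals $I$, all $t\ge0$ and all $v\in V$,
$$
\sup_{x\in I}|g_tu(f(x))v|\gg_V|I|^{O_V(1)}2^{t/N}|v|.
$$
\end{lem}

\begin{proof}
Let $\operatorname{pr}$ be the projection onto the expanding eigenspaces of $g_t$, on which the eigenvalues are at least $2^{t/N}$. Take distinct points $y_0,\dots,y_N$ on the curve $\gamma(x)=(x,\dots,x^{n-1},\pm x^n)$, $0\le x\le1$. Any $N$ of the vectors $w_i=(y_i,1)$ form a basis. We claim that $\operatorname{pr}(u(y_i)v)=0$ for all $i$ forces $v=0$.

Omit one vector $w_j$. For $i\ne j$, let $\sigma_i(t)\in G$ multiply $w_i$ by $2^{-nt/N}$ and the other basis vectors by $2^{t/N}$. Then $u(y_i)\sigma_i(t)u(y_i)^{-1}$ is conjugate to $g_t$ under the stabilizer of $\R e_N$, and that stabilizer preserves $\ker\operatorname{pr}$. So $\sigma_i(t)v$ is bounded for $t\ge0$. The $\sigma_i(t)$ are simultaneously diagonal and their product is $1$, so they all fix $v$.

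Thus $v$ is annihilated by $w_i\otimes\xi_{ij}-\frac1NI_N$, where the linear form $\xi_{ij}$ equals $1$ at $w_i$ and vanishes at $w_l$ for $l\ne i,j$. For fixed $i$ the $N$ forms $\xi_{ij}$ are independent, so their differences span $w_i^\perp$. The spaces $w_i\otimes w_i^\perp$ generate $\fg$, and the claim follows.

By compactness, $\max_i|\operatorname{pr}(u(y_i')v)|\gg|v|$ whenever each $y_i'$ is close to $y_i$. For $I=[x_0,x_0+r]$, Taylor's formula gives
$$
f(x_0+rx)=f(x_0)+M\big(\gamma(x)+O(r)\big),\qquad\|M^{\pm1}\|\ll r^{-n}.
$$
Choose the sign in $\gamma$ so that $\det M>0$. Then $u(My)=zu(y)z^{-1}$ for some $z\in G$ that commutes with $g_t$ and has norm $\ll r^{-O(1)}$. The lemma follows.
\end{proof}

Let $H\cong\mathrm{SL}_2(\R)$ act on the first and last coordinates. With $E_{ij}$ the elementary matrices, put
$$
u_r:=I_N+rE_{1N},\qquad a_\ell:=\operatorname{diag}(2^\ell,1,\dots,1,2^{-\ell}),
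$$
so that $a_\ell u_ra_{-\ell}=u_{4^\ell r}$. Define
$$
\pi(g):=[g^{-1}E_{N1}g]\in\mathbb P(\fg),\qquad\cF:=\pi(G).
$$
The fibres of $\pi$ are the cosets $P^-g$, where $P^-$ is the parabolic subgroup not expanded by $a_\ell$, $\ell>0$. The group $G$ acts on the compact manifold $\cF$ by conjugation. We write $|E|$ for the $\mathrm{SO}(N)$-invariant probability measure of $E\subseteq\cF$, and we represent points of $\cF$ by unit matrices. A \emph{slab of width $\Delta$} is a set $\{Y\in\cF:|\langle Y,Z\rangle|\le\Delta\}$ with $Z\in\fg$ and $\|Z\|=1$.

Fix a small $\eps=\eps(n)>0$, let $t$ be large, and put $R=2^{\eps t}$. It suffices to prove Theorem \ref{EE} for intervals $I=[x_0,x_0+R^{-2}]$, with error $O(|I|R^{-c}\|\phi\|_\Lip)$. Let $p$ be the Taylor polynomial of $f$ at $x_0$ of degree $\lceil1/\eps\rceil$, so that $|f-p|\ll4^{-t}$ on $I$. Choose $k\in\mathrm{SO}(n)\subset G$ with $kf'(x_0)\in\R e_1$. Let $\nu$ be the law of
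$$
u_rkg_tu(p(x))\Gamma,\qquad(r,x)\text{ uniform in }[0,R]\times I,
$$
and put $\nu_\ell:=a_{-\ell}\nu$. Up to an error $u(O(1/R))$, applying $u_r$ amounts to translating $x$ by $O(R2^{-t})$. So it is enough to prove
\begin{equation}\label{Goal}
\int\phi\,d\nu\ll R^{-c}\qquad\text{when }\int\phi\,d\mu_X=0\text{ and }\|\phi\|_\Lip\le1.
\end{equation}
The average over $r$ also gives, in total variation,
\begin{equation}\label{Invariance}
\|u_r\nu_\ell-\nu_\ell\|\le2\cdot4^\ell/R\qquad(|r|\le1).
\end{equation}

\begin{lem}\label{NonConc}
There is $\kappa=\kappa(n)>0$ such that, for $1\le2^\ell\le R$, $A\ge N$ and every slab $\Sigma$ of width $\Delta\in[1/R,1]$,
\begin{enumerate}[(a)]
\item $\nu_\ell(X\setminus G_A\Gamma)\ll A^{-\kappa}$;
\item $\nu_\ell\{g\Gamma:g\in G_A,\ \pi(g)\in\Sigma\}\ll A^{O(1)}\Delta^\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $r$ and put $h(x)=a_{-\ell}u_rkg_tu(p(x))$. Only finitely many representations $V$ occur below. If $\eps$ is small enough, Lemma \ref{Expansion} applied to $p$ gives for each of them
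\begin{equation}\label{Growth}
\sup_I|h(x)v|\gg|v|+2^{t/(2N)}\operatorname{dist}(v,V^G).
\end{equation}
Taking for $V$ the exterior powers of $\R^N$, we obtain (a) from (F2) and (F4).

For (b), let $G^m$ act on $\mathcal V=\fg^{\otimes m}$, of dimension $l=m^m$. Consider the linear form $\Xi(Z_1\otimes\dots\otimes Z_m)=\prod_i\operatorname{tr}(E_{N1}Z_i)$. Let $S$ be the unimodular map that multiplies $\ker\Xi$ by $\Delta^{1/l}$ and its orthogonal complement by $\Delta^{1/l-1}$. For $\mathbf x\in I^m$ put $\mathbf h(\mathbf x)=(h(x_1),\dots,h(x_m))$.

We check that (F2) applies to $S\mathbf h$ and the lattice $\mathcal V_\Z$. Let $w$ be the integral multivector of a proper nonzero primitive subgroup. As $\mathcal V$ is irreducible, some factor of $G^m$ does not fix $w$. The fixed space of this factor is rational, so its distance from $w$ is $\gg1$. Apply \eqref{Growth} first to this factor and then to the others. We get $\sup|S\mathbf h(\mathbf x)w|\gg\Delta2^{t/(2N)}$, which exceeds $1$ for large $t$.

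Let $I'\subseteq I$ consist of those $x$ for which $h(x)\Gamma$ lies in the set in (b). For $\mathbf x\in I'^m$, choose corresponding elements $h_i\in h(x_i)\Gamma\cap G_A$. Let $w_0\in\mathcal V_\Z$ be the alternating tensor of a basis of $\fg_\Z$. The vector $v=(h_1,\dots,h_m)w_0$ lies in $\mathbf h(\mathbf x)\mathcal V_\Z$ and has norm at most $A^{O(1)}$. Moreover $\Xi(v)$ is a fixed multiple of the determinant of the $m$ vectors $h_i^{-1}E_{N1}h_i\in\fg$. Their directions lie in $\Sigma$, so $\Xi(v)\ll A^{O(1)}\Delta$. Hence $0<|Sv|\ll A^{O(1)}\Delta^{1/l}$, and (F2) gives $(|I'|/|I|)^m\ll A^{O(1)}\Delta^c$.
\end{proof}

The curves $r\mapsto\pi(u_rg)$ are conics, and two points determine such a conic. As in Drury's argument for lines \cite{Dru83}, this gives the bound $|E|^2$ for the conics that meet $E$ substantially. The next lemma improves on that bound when $E$ is not concentrated in slabs.

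\begin{lem}\label{Incidence}
Let $0<\beta<1$, $A\ge N$ and $J\ge1$. Let $E\subseteq\cF$ be a Borel set with $|E|\le\beta$, and suppose that $|E\cap\Sigma|\le\beta/J$ for every slab $\Sigma$ of width $\beta^{1/(8m)}$. Let $\mathcal G$ be the set of $g\in G_A$ such that $\pi(u_rg)\in E$ for a set of $r\in[-1,2]$ of measure at least $1/A$. Then
$$
\mu_G(\mathcal G)\ll A^{O(1)}\beta^2\big(J^{-1}+\beta^c\big)^{1/m}.
$$
\end{lem}

\begin{proof}
Put $Y_r=u_{-r}E_{N1}u_r$. A computation in $\mathrm{SL}_2(\R)$ shows that $\exp(sY_{r'})$ carries $[Y_r]$ to $[Y_{r''}]$ when
$$
s=\frac1{r'-r''}-\frac1{r'-r}.
$$
For $g\in\mathcal G$, consider triples $r,r',r''$ from the given set with $|r-r'|,|r''-r'|\ge1/(4A)$. They have measure $\gg A^{-3}$. An element of $H$ of norm at most $A^{O(1)}$ carries $([Y_r],[Y_{r'}])$ to $([E_{N1}],[E_{1N}])$. The latter pair has an open orbit in $\cF^2$, because its two stabilizers are opposite parabolic subgroups. So the image of $\mu_G|_{G_A}$ under $g\mapsto(\pi(u_rg),\pi(u_{r'}g))$ has density $\ll A^{O(1)}$. Changing variables from $r''$ to $s$, we find, for some $S=A^{O(1)}$,
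$$
\mu_G(\mathcal G)\ll A^{O(1)}\int_E\int_E\int_{-S}^S1_E\big(\exp(sY')\cdot Y\big)\,ds\,dY\,dY'.
$$

Let $\varrho$ be the unitary quasi-regular representation of $G$ on $L^2(\cF)$. We may assume $|E|>0$. Put
$$
T_Y=\frac1{2S}\int_{-S}^S\varrho(\exp sY)\,ds,\qquad T=\frac1\beta\int_ET_Y\,dY,\qquad\varphi=|E|^{-1/2}1_E.
$$
These operators are self-adjoint contractions that preserve positivity. By the spectral theorem and Jensen's inequality,
\begin{equation}\label{Power}
\mu_G(\mathcal G)\ll A^{O(1)}\beta^2\langle T\varphi,\varphi\rangle\le A^{O(1)}\beta^2\|T^m\varphi\|_2^{1/m}.
\end{equation}

Expand $T^m$ as an integral over $(Z_1,\dots,Z_m)\in E^m$. The tuples in which some $Z_i$ lies within $\beta^{1/(8m)}$ of the span of its predecessors contribute at most $m/J$ to $\|T^m\varphi\|_2$. Every other tuple has determinant at least $\beta^{1/8}$ in absolute value.

For such a tuple, the map $\mathbf s\mapsto\prod_i\exp(s_iZ_i)$ is polynomial. Its Jacobian with respect to $\mu_G$ is a polynomial of bounded degree, of size $\gg\beta^{1/8}$ at $\mathbf s=0$. By (F1), it exceeds $\beta^{1/4}$ in absolute value outside a proportion $O(\beta^c)$ of $[-S,S]^m$. On the remaining set the map is $O(1)$ to one, by B\'ezout's theorem. There the image of normalized Lebesgue measure has density $\ll\beta^{-1/4}$ and is supported in $G_{A'}$, with $A'=A^{O(1)}$. Since $G_{A'}$ is $\mathrm{SO}(N)$-invariant,
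$$
\|T_{Z_1}\cdots T_{Z_m}\varphi\|_2\ll\beta^c+\beta^{-1/4}\mu_G(G_{A'})\|\varphi\|_1\ll\beta^c+A^{O(1)}\beta^{1/4}.
$$
Inserting this in \eqref{Power} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{EE}}
Write $\fg=\mathfrak k\oplus\fr$, where $\mathfrak k$ consists of the block diagonal matrices for the splitting $\langle e_1,e_N\rangle\oplus\langle e_2,\dots,e_n\rangle$, and $\fr$ of the off-diagonal blocks. Then $\mathfrak k$ is the sum of the Lie algebras of $H$ and of its centralizer. It normalizes $\fr$, which has dimension $4(n-1)$ and on which $a_\ell$ has eigenvalues $2^{\pm\ell}$. A subscript $\rho$ on $\mathfrak k$, $\fr$ or $P^-$ denotes the open $\rho$-ball about zero or the identity. For small $\rho$ put
$$
\cB_\ell(\rho):=\exp(\mathfrak k_\rho)\exp(\fr_{\rho2^{-\ell}}).
$$
Uniformly in $\ell\ge0$ we have $\cB_\ell(\rho)^{\pm1}\cB_\ell(\rho)^{\pm1}\subseteq\cB_\ell(O(\rho))$ and $\mu_G(\cB_\ell(\rho))\asymp\rho^m2^{-4(n-1)\ell}$. Fix a small $\rho_0$ and write $\cB_\ell=\cB_\ell(\rho_0)$. For $\rho\le\rho_0$ this set is covered by $O(\rho^{-m})$ left translates of $\cB_\ell(\rho)$. Hence
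\begin{equation}\label{Cover}
\mu_X(\cB_\ell B)\ll\rho^{-m}\mu_X(\cB_\ell(\rho)B)\qquad(B\subseteq X).
\end{equation}
For $b\in\cB_\ell(\rho)$ and $r\in[-1,2]$, triangular decomposition in $H$ gives
\begin{equation}\label{Commute}
u_rb=b'\exp(Z)\,u_{r'},\qquad b'\in P^-_{O(\rho)},\quad Z\in\fr_{O(\rho2^{-\ell})},
\end{equation}
where $r\mapsto r'$ is within $O(\rho)$ of the identity in $C^1$.

\begin{lem}\label{Step}
There is $c_0=c_0(n)>0$ with the following property. Suppose that $16^\ell\le R^{1/2}$, that $\beta\ge2^{-4n\ell}$ is sufficiently small, and that $\eta\ge\beta^{c_0}$. If a compact set $B\subset X$ satisfies
$$
\nu_\ell(B)\ge\eta,\qquad\mu_X(\cB_\ell B)\le\beta,
$$
then some compact set $B'$ satisfies $\nu_{2\ell}(B')\ge\eta/10$ and $\mu_X(\cB_{2\ell}B')\le\beta^{2+c_0}$.
\end{lem}

\begin{proof}
By Lemma \ref{NonConc}(a) there is $A\ll\eta^{-O(1)}$, with $A\ge N/\eta$, such that $\Omega=\{g\in G_A:a_\ell g\Gamma\in B\}$ satisfies $\nu_{2\ell}(\Omega\Gamma)\ge3\eta/4$. For a small constant $\rho_1$, put $\Omega^+=\exp(\fr_{\rho_14^{-\ell}})\Omega$. Then $a_\ell P^-_{\rho_1}\Omega^+\Gamma\subseteq\cB_\ell B$. By (F4) we get $\mu_G(P^-_{\rho_1}\Omega^+)\ll A^{O(1)}\beta$. Therefore $|\pi(\Omega^+)|\le\beta_1$ for some $\beta_1$ with $\beta\le\beta_1\ll A^{O(1)}\beta$.

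Put $\Delta=\beta_1^{1/(8m)}\ge2^{-\ell}$ and $J=\Delta^{-\kappa/2}$. Remove slabs of width $\Delta$ from $\pi(\Omega^+)$, one at a time, as long as one of them contains more than $\beta_1/J$ of the remaining measure. After at most $J$ steps we reach a set $E$ to which Lemma \ref{Incidence} applies with $\beta_1$ in place of $\beta$. Let $\Omega_1$ consist of the $g\in\Omega$ for which $\pi(g)$ avoids the doubles of the removed slabs. If $c_0$ is small, Lemma \ref{NonConc}(b) and the inequality $A^{O(1)}4^{-\ell}\le\Delta$ give
\begin{equation}\label{Pruned}
\nu_{2\ell}(\Omega_1\Gamma)\ge\eta/2,\qquad\pi\big(\exp(\fr_{\rho_14^{-\ell}})\Omega_1\big)\subseteq E.
\end{equation}

By \eqref{Invariance}, the lattices $\Lambda$ such that $u_r\Lambda\in\Omega_1\Gamma$ for a set of $r\in[0,1]$ of measure at least $\eta/8$ have $\nu_{2\ell}$-measure at least $\eta/8$. Let $B'$ be a compact set of such lattices, of measure at least $\eta/10$. By (F4), each $\Lambda\in B'$ has a lift $g\in G_{2A}$ with $u_rg\in\Omega_1$ for a set of $r$ of measure $\gg A^{-O(1)}$. Let $\rho_2$ be a much smaller constant than $\rho_1$. By \eqref{Commute} and \eqref{Pruned}, $\cB_{2\ell}(\rho_2)g$ lies in the set $\mathcal G$ of Lemma \ref{Incidence}, taken with $A^{O(1)}$ in place of $A$. That lemma and \eqref{Cover} yield
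$$
\mu_X(\cB_{2\ell}B')\ll A^{O(1)}\beta^{2+c}.
$$
This is at most $\beta^{2+c_0}$ when $c_0$ and $\beta$ are small.
\end{proof}

We now prove \eqref{Goal}. Put $\phi_\ell(\Lambda)=\int_0^1\phi(a_\ell u_r\Lambda)\,dr$. By (F3) we have $\|\phi_\ell\|_2\ll2^{-c\ell}$. By \eqref{Commute}, $\phi_\ell$ changes by $O(\rho)$ under $\cB_\ell(\rho)$.

Let $2^\ell=R^{\eps_1}$ and $\eta=2^{-\eps_2\ell}$, with small $\eps_1,\eps_2$ depending on $n$, and suppose that $|\int\phi\,d\nu|\ge5\eta$. By \eqref{Invariance}, $|\int\phi_\ell\,d\nu_\ell|\ge4\eta$. So there is a compact set $B$ with $\nu_\ell(B)\ge\eta$ on which $|\phi_\ell|\ge2\eta$. On $\cB_\ell(c\eta)B$ we still have $|\phi_\ell|\ge\eta$. Chebyshev's inequality and \eqref{Cover} give
$$
\mu_X(\cB_\ell B)\le2^{-\theta\ell}\quad\text{for some }\theta=\theta(n)>0.
$$
Each application of Lemma \ref{Step} doubles $\ell$ and multiplies $\theta$ by $1+c_0/2$. After a number of steps depending only on $n$, we have $\theta>4n$. We choose $\eps_1$ so that $16^\ell\le R^{1/2}$ throughout. The final set $B$ has $\nu_\ell(B)\gg\eta$, so it meets $G_A\Gamma$ for some $A\ll\eta^{-O(1)}$. By (F4),
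$$
\eta^{O(1)}2^{-4(n-1)\ell}\ll\mu_X(\cB_\ell B)\le2^{-4n\ell}.
$$
This is impossible for small $\eps_2$ and large $t$. Hence \eqref{Goal} holds, and Theorem \ref{EE} is proved.\qed

\section{Diophantine approximation on nondegenerate manifolds}\label{Approx}

\subsection{Reduction to the unit cube}
Call a smooth embedding $f:[0,1]^d\to\R^n$ \emph{standard} if $\det(\partial_1f,\dots,\partial_1^nf)$ is nowhere zero. The proof of the next lemma uses Sprind\v{z}uk's fibering by monomial curves, as in \cite{Ber15}.

\begin{lem}\label{Standard}
Outside a set of dimension at most $d-1$, every point of $\cM$ is the image of the centre of the cube under a standard map into $\cM$.
\end{lem}

\begin{proof}
Let $\varphi$ be a local parametrization whose derivatives of order at most $l$ at $0$ span $\R^n$. Put $\sigma(t)=(t^{a_1},\dots,t^{a_d})$ with $a_i=(l+1)^d+(l+1)^{i-1}$. Substituting $\sigma(t)$ sends the monomials of degree at most $l$ to distinct powers of $t$, and all other monomials to higher powers than these. So the derivatives of $\varphi\circ\sigma$ at $0$ span $\R^n$, and its Wronskian vanishes to finite order there.

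Let $W(x,t)$ be the determinant of the first $n$ derivatives of $t\mapsto\varphi(x+\sigma(t))$. Some $\partial_t^iW$ is nonzero near the origin. So the zero set of $W$ there lies in finitely many hypersurfaces and has dimension at most $d$. Hence the points $x$ near $0$ with $W(x-\sigma(t),t)=0$ for all $t$ in a fixed small interval $(0,t_0)$ form a set of dimension at most $d-1$. For any other $x$, choose $t$ with $W(x-\sigma(t),t)\ne0$. Then
$$
(x_1,x')\mapsto\varphi\big(x+\sigma(t+x_1)-\sigma(t)+(0,x')\big)
$$
is standard on a small cube about $0$, after rescaling.
\end{proof}

We shall have $\delta_n<1$, so the exceptional set is $\cH^{d-\delta}$-null. From now on $f$ is a standard map, and $\cU:=[-1,1]^n$. After shrinking the cube and translating by an integer vector, we may assume that $f$ takes values in $\cU$.

\subsection{A tree with few states}
We fix a small $\gamma=\gamma(n)>0$, to be determined in the course of the proof, and put $\delta_n=\gamma/4$. Let $D\ge1/\gamma$ be a large integer, let $0\le\delta\le\delta_n$, and let $0<\eps\le\delta_n$ be arbitrary. Let $\rho$ be small in terms of all these, and put $\rho_j=\rho2^{-\gamma j}$. Implied constants may depend on these parameters and on $f$, except that the constant in an exponent $O(\gamma j)$ depends only on $n$.

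The group $G$ acts projectively on $\R^n$ through $y\mapsto(y,1)$. Under this action $u(b)$ is translation by $-b$ and $g_t$ is multiplication by $2^t$. We ignore the sign of a matrix, which affects neither points nor lattices. The maps $u(b)g_1$, $b\in\{\pm1\}^n$, send the dyadic children of $\cU$ onto $\cU$. We now perturb the dyadic tree so that few lattices occur in it.

A \emph{node} $\alpha$ of level $|\alpha|=j$ is a string of $j$ digits $b\in\{\pm1\}^n$. We define $h_\alpha\in G$ inductively, starting from $h_\emptyset=I_N$. The \emph{state} $s(\alpha)$ consists of
\begin{itemize}
\item the level $j$ and the lattice $\Lambda_s=h_\alpha\Z^N$;
\item the word $(\omega_i)_{i\le j,\,D\mid i}$, where $\omega_i=D\lfloor L(h_\beta\Z^N)/D\rfloor$ coordinatewise and $\beta$ is the ancestor of $\alpha$ of level $i$.
\end{itemize}
By (F4), the lattices with $|L(\Lambda)|\ll j+1$ admit a $\rho_j$-dense set $X_j$ of size $\ll(j+1)^n\rho_j^{-m}$. For each state $s$ of level $j$ and each digit $b$, choose
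$$
\tau_{s,b}=k\,g_{-C\rho_j}u(b)g_1\quad\text{with}\quad\|k-I_N\|\ll\rho_j\quad\text{and}\quad\tau_{s,b}\Lambda_s\in X_j.
$$
Here $C=C(n)$ is so large that
\begin{equation}\label{Children}
\cU\subseteq\bigcup_b\tau_{s,b}^{-1}\cU.
\end{equation}
Put $h_{\alpha b}=\tau_{s(\alpha),b}h_\alpha$. The state of $\alpha b$ depends only on $s=s(\alpha)$ and $b$, and we denote it by $s_b$. The \emph{cell} of $\alpha$ is $h_\alpha^{-1}(3\cU)$. Fix a small open neighbourhood $\mathcal O$ of the identity in $G$, and a compact neighbourhood $\mathcal O_0\subset\mathcal O$.

\begin{lem}\label{Tree}
If $\rho$ is sufficiently small, the following hold.
\begin{enumerate}[(a)]
\item Cells are nested. If $\beta$ lies $i$ generations below $\alpha$, then $h_\beta h_\alpha^{-1}=kg_iu(y)$ with $k\in\mathcal O_0$ and $y\in\R^n$.
\item Among the nodes $i$ generations below $\alpha$, only $O(2^{\eps i})$ have cells meeting a given ball of radius $O(2^{-|\alpha|-i})$.
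\item If $y$ lies in the cell of $\alpha$, then $|L_y(i)-\omega_i|\le2D$ for all entries of the word of $\alpha$.
\item There are $\ll2^{O(\gamma j)}$ states of level $j$.
\item If $\cH^{n-\delta}(Z)=0$, the infinite paths whose cells shrink to a point of $Z$ can be covered by nodes $\alpha$ with $\sum2^{(\delta-n)|\alpha|}$ arbitrarily small.
\end{enumerate}
\end{lem}

\begin{proof}
On $4\cU$, the map $\tau_{s,b}^{-1}$ is within $O(\rho_j)$ of $y\mapsto(y+b)/2$ in $C^1$. So cells are nested, and a composite of $i$ successive such maps has derivative $2^{-i}(I_n+O(\sum\rho_j))$. A projective map that is $C^1$-close to the identity on a cube comes from a matrix close to the identity. This proves (a).

Fix $l$ with $5^n\le2^{\eps l}$. For small $\rho$, any $l$ successive generations are close to the dyadic ones. So a point lies in at most $5^n$ cells of any one of the first $l$ generations below a node. Iterating, and then comparing volumes, gives (b).

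By (a), $\Lambda_{|\alpha|}(y)$ is a bounded translate of $h_\alpha\Z^N$ for $y$ in the cell of $\alpha$. This gives (c) when $D$ is large. Consequently $|\omega_{i+D}-\omega_i|\le5D$, so there are at most $11^{Nj/D}$ words of level $j$. This proves (d).

For (e), let $y$ be the limit point of a path $(b_i)$ and put $y^0=\sum2^{-i}b_i$. Call $l$ \emph{bad} for the path if some coordinate is constant on $b_{l+2},\dots,b_{l+1+r}$, where $r=\lceil\gamma l/2\rceil$. The paths for which $l$ is bad can be covered at total cost $\ll2^{\delta(l+r)-r}$. This is summable in $l$, so we may discard the paths with infinitely many bad $l$.

It remains to treat the paths through a given node of level $j$ that have no bad $l\ge j$. Suppose that two of them split at a node $\alpha$ of level $l$. Their points $y^0$ are at distance at least $2^{-l-r}$. On the other hand $h_\alpha(y)=\sum_{i>l}2^{l-i}b_i+O(\rho_l)$, and $\rho_l$ is much smaller than $2^{-r}$. By (a), $y\mapsto y^0$ is therefore bi-Lipschitz on this set of paths. The points $y^0$ with $y\in Z$ thus form an $\cH^{n-\delta}$-null set, and a dyadic cover of it gives the required nodes.
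\end{proof}

\subsection{Integration over the manifold}
A \emph{field} is a function $F(y,e)$ of a point $y\in\R^n$ and a Euclidean unit vector $e$. Functions of $y$ alone are also regarded as fields. For $h\in G$, let $h^*F(y,e)$ be the value of $F$ at $h(y)$ and the direction of $dh_y(e)$. With $e(x)$ the direction of $\partial_1f(x)$, put
$$
\cI_f(F):=\int_{[0,1]^d}F(f(x),e(x))\,dx,\qquad\cR F(y,e):=\int_\R F(y+re,e)\,dr.
$$
The X-ray transform $\cR F$ is a function on the space of oriented lines, which carries a measure invariant under rigid motions. Define
$$
\|F\|_*:=\sup_{k\in\mathcal O}\|\cR(k^*F)\|_{L^1}.
$$

For a function $\varphi$ of $y$ alone, Plancherel's theorem gives $\|\cR\varphi\|_2^2\asymp\int|\widehat\varphi(\xi)|^2|\xi|^{-1}d\xi$. This is the smoothing that underlies the classical slicing theorems; see \cite{Mat95}. Splitting the integral at $|\xi|=2^{2\ell/(n+2)}$, we obtain
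\begin{equation}\label{Xray}
|\widehat\varphi(\xi)|\le a2^{-\ell}(1+|\xi|)\ \text{for all }\xi\quad\Longrightarrow\quad\|\cR\varphi\|_2^2\ll2^{-\frac{2\ell}{n+2}}\big(a^2+\|\varphi\|_2^2\big).
\end{equation}

\begin{lem}\label{Lines}
There is $c_1\in(0,1)$, depending on $n$ but not on $\gamma$, such that for every state $s$ of level $j$ and every Lipschitz field $E$ supported over $4\cU$,
$$
\sum_{s(\alpha)=s}|\cI_f(h_\alpha^*E)|\ll2^{\eps j}\big(\|E\|_*+2^{-c_1j}\|E\|_\Lip\big).
$$
\end{lem}

\begin{proof}
By Fubini's theorem we may assume $d=1$. Let $\chi_0\ge0$ be a Lipschitz function on $G$, equal to $1$ on $\mathcal O_0u(6\cU)$, and compactly supported in the open set of products $kw$ with $k\in\mathcal O$ and $w$ a rigid motion. For a unit vector $e$ put
$$
\Psi_e(g)=\chi_0(g)\,|\cR(g^*E)(0,e)|,\qquad\Phi_e(\Lambda)=\sup\{\Psi_e(g):g\Lambda=\Lambda_s\}.
$$
As a function of $(\Lambda,e)$, $\Phi_e(\Lambda)$ has Lipschitz norm $\ll\|E\|_\Lip$. By unfolding,
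$$
\int\Phi_e\,d\mu_X\le\int\Psi_e\,d\mu_G\ll\int_{\mathcal O}\int|\cR((kw)^*E)(0,e)|\,dw\,dk\ll\|E\|_*.
$$

Write $h_\alpha=k_\alpha g_ju(y_\alpha)$ and $I_\alpha=\{x:|f(x)-y_\alpha|\le6\cdot2^{-j}\}$. If $\cI_f(h_\alpha^*E)\ne0$, then $I_\alpha$ has measure and diameter $\asymp2^{-j}$. The $O(2^{\eps j})$ nodes with $I_\alpha$ within $O(2^{-j})$ of an endpoint contribute $\ll2^{(\eps-1)j}\|E\|_\Lip$. For the other nodes, take any $x\in I_\alpha$ and put $z=2^j(f(x)-y_\alpha)$. Replacing the curve by its tangent line at $x$ gives
$$
|\cI_f(h_\alpha^*E)|\ll2^{-j}|\cR(k_\alpha^*E)(z,e(x))|+4^{-j}\|E\|_\Lip.
$$
The element $k_\alpha u(-z)$ carries $\Lambda_j(f(x))$ to $\Lambda_s$, so the transform here is bounded by $\Phi_{e(x)}(\Lambda_j(f(x)))$. Average over $x\in I_\alpha$ and use Lemma \ref{Tree}(b). The sum in the lemma is then
$$
\ll2^{\eps j}\Big(\int_0^1\Phi_{e(x)}\big(\Lambda_j(f(x))\big)\,dx+2^{-j}\|E\|_\Lip\Big).
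$$
Cut $[0,1]$ into intervals of length about $2^{-cj/2}$, with $c$ as in Theorem \ref{EE}. Freeze $e(x)$ on each interval and apply that theorem.
\end{proof}

\begin{defn}
A \emph{system of height $T$ and size $K$} assigns to each state $s$ of level at most $T$ a weight $q_s\in[0,2^\delta]$ and a field $F_s\ge0$ supported over $3\cU$, such that
$$
\int\|F_s(y,\cdot)\|_\Lip\,dy\le K.
$$
Some states, including all those of level $T$, are \emph{terminal}; they have $q_s=0$ and $\|F_s\|_\Lip\le K$. All other states satisfy
\begin{equation}\label{Recursion}
F_s=q_s\sum_b\tau_{s,b}^*F_{s_b}.
\end{equation}
\end{defn}

Let $w_\alpha\le2^{\delta|\alpha|}$ be the product of the weights of the strict ancestors of $\alpha$. Expand \eqref{Recursion} through $i$ generations and integrate over a ball $B$ of radius $2^{-i}$. By Lemma \ref{Tree}(a,b), the terminal nodes of generation $l<i$ contribute $\ll K2^{(\delta+\eps)l-ni}$, and generation $i$ contributes $\ll K2^{(\delta+\eps-n)i}$. Thus
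\begin{equation}\label{Frostman}
\int_B\|F_s(y,\cdot)\|_\Lip\,dy\ll K2^{(\gamma-n)i}.
\end{equation}

Let $F^{(\ell)}$ be the average of $\exp(2^{-\ell}Z)^*F$ over $Z$, taken against a fixed smooth probability density supported near $0\in\fg$. Put $\vartheta=c_1/(2n+2)$. For $s=s(\alpha)$ of level $j$ define
$$
\widetilde F_s:=F_s^{(\lfloor\vartheta j\rfloor)},\qquad M(\alpha):=w_\alpha\cI_f(h_\alpha^*F_s),\qquad\widetilde M(\alpha):=w_\alpha\cI_f(h_\alpha^*\widetilde F_s).
$$

\begin{lem}\label{Trace}
There is $c_2>0$, depending only on $n$, such that the following hold for all sufficiently small $\gamma$. The estimates are uniform in the system and in $j\le T$.
\begin{enumerate}[(a)]
\item $\sum_{|\alpha|=j}|M(\alpha)-\widetilde M(\alpha)|\ll K2^{-c_2j}$.
\item $\sum_{|\alpha|=j}M(\alpha)\ll2^{O(\gamma j)}\max_s\iint F_s\,dy\,de+K2^{-c_2j}$, where $s$ runs over the states of level $j$.
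\item Let $F_\emptyset$ be the field of the root. For systems of bounded size and arbitrary height, the functions $z\mapsto\cI_{f+z}(F_\emptyset)$ on $\R^n$ are uniformly bounded and equicontinuous.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s$ have level $j$, and put $\ell=\lfloor\vartheta j\rfloor$. Define
$$
E_s=\widetilde F_s-F_s\ \text{ if $s$ is terminal},\qquad E_s=\widetilde F_s-q_s\sum_b\tau_{s,b}^*\widetilde F_{s_b}\ \text{ otherwise}.
$$
Let $E=k^*E_s$ with $k\in\mathcal O$. By \eqref{Frostman},
$$
\sup_y\|E(y,\cdot)\|_\Lip\ll K2^{\gamma\ell},\qquad\|E\|_\Lip\ll K2^{2\ell}.
$$
Moreover $E$ is a bounded sum of averages of differences $g^*F-g'^*F$. Here $g$ and $g'$ are within $O(2^{-\ell})$ of the identity, and $\int\|F(y,\cdot)\|_\Lip\,dy\ll K$. A change of variables shows that, for fixed $e$, the Fourier transform of $E(\cdot,e)$ is $\ll K2^{-\ell}(1+|\xi|)$.

Cover the sphere by caps of radius $\sigma$. Freeze the second argument of $E$ on each cap and apply \eqref{Xray}. This gives
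$$
\|\cR E\|_{L^1}\ll K2^{\gamma\ell}\big(\sigma+\sigma^{-n}2^{-\ell/(n+2)}\big).
$$
With $\sigma=2^{-\ell/((n+1)(n+2))}$ and $\gamma$ small, we get $\|E_s\|_*\ll K2^{-c\ell}$. Now apply Lemma \ref{Lines} and sum over the states, using Lemma \ref{Tree}(d):
$$
\sum_{|\alpha|=j}w_\alpha|\cI_f(h_\alpha^*E_{s(\alpha)})|\ll K2^{O(\gamma j)}\big(2^{-c\vartheta j}+2^{(2\vartheta-c_1)j}\big)\ll K2^{-c_2j}.
$$
By telescoping, $\widetilde M(\alpha)-M(\alpha)$ is the sum of $w_\beta\cI_f(h_\beta^*E_{s(\beta)})$ as $\beta$ runs over $\alpha$ and its descendants. This proves (a).

Part (b) follows from (a) and Lemma \ref{Lines} applied to $\widetilde F_s$, since $\|\widetilde F_s\|_*\ll\iint F_s$.

The functions in (c) vanish outside a fixed bounded set of $z$, and on that set (a) holds uniformly for the maps $f+z$. Up to an error $O(K2^{-c_2j})$, $\cI_{f+z}(F_\emptyset)$ is the sum of $\widetilde M(\alpha)$ over level $j$ and of $M(\alpha)$ over the terminal nodes of lower level. This sum has Lipschitz norm $O_j(K)$ in $z$, whatever the height. As $j$ is arbitrary, (c) follows.
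\end{proof}

\subsection{Optimal covers}
Let $\cP$ be a parametric Borel set and let $\cK\subseteq\cP\cap\cU$ be compact. Call a state, or a node in that state, \emph{live} if some $y\in\cK$ satisfies $|L_y(i)-\omega_i|\le2D$ for all entries of its word. Ancestors of live nodes are live. By Lemma \ref{Tree}(c), every node whose cell meets $\cK$ is live. Conversely,
\begin{equation}\label{Live}
\text{a point that lies in a live cell of every level belongs to }\cP.
\end{equation}
Indeed, by compactness its combined graph is within $4D$ of that of a single point of $\cK$ at all multiples of $D$, and $\cP$ is parametric.

Fix $T$. At level $T$ put $V(s)=1$ for live states and $V(s)=0$ for the others. At lower levels use Frostman's recursion
$$
V(s)=\min\Big\{1,\ 2^{\delta-n}\sum_bV(s_b)\Big\}.
$$
Let $V_T$ be the value at the root. It is the least value of $\sum2^{(\delta-n)|\alpha|}$ over families of nodes of level at most $T$ that contain an ancestor of every live node of level $T$, a node counting as its own ancestor. The minimum is attained by the family $\mathcal Z_T$ of nodes at which $V=1$ for the first time. By \eqref{Children}, the sets $h_\alpha^{-1}\cU$ with $\alpha\in\mathcal Z_T$ cover $\cK$. Hence
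\begin{equation}\label{Large}
\cH^{n-\delta}(\cK)>0\quad\Longrightarrow\quad\inf_TV_T>0.
\end{equation}
In the other direction, \eqref{Live}, Lemma \ref{Tree}(e) and the compactness of the space of paths give
\begin{equation}\label{Small}
\cH^{n-\delta}(\cP)=0\quad\Longrightarrow\quad V_T\to0\text{ as }T\to\infty.
\end{equation}
We shall also use that a Borel set of positive $\cH^s$-measure contains a compact set of positive $\cH^s$-measure \cite[Chapter 8]{Mat95}.

\subsection{The convergence aspect}

\subsubsection{Proof of Theorem \ref{Hausdorff}(a)}
By Lemma \ref{Standard}, it suffices to show that $\cH^{d-\delta}(\cK)=0$ for every compact $\cK\subseteq\cP\cap f([\frac14,\frac34]^d)$. Fix a smooth function $\chi\ge0$ that equals $1$ on $2\cU$ and is supported in $3\cU$.

We define a system of height $T$. States with $V(s)=1$ are terminal, with $F_s=\chi$. The remaining states of level $T$ have $F_s=0$. All other states have $q_s=2^\delta$. By Lemma \ref{Tree}(a) we have $\int F_s\asymp V(s)\le1$, so the size is $O(1)$. By \eqref{Small},
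$$
\int_{\R^n}\cI_{f+z}(F_\emptyset)\,dz=\int F_\emptyset\asymp V_T\to0.
$$
The integrands are nonnegative, and they are equicontinuous by Lemma \ref{Trace}(c). Therefore they tend to zero at $z=0$; that is,
$$
\sum_{\alpha\in\mathcal Z_T}2^{\delta|\alpha|}\cI_f(h_\alpha^*\chi)\to0.
$$
If $h_\alpha^{-1}\cU$ meets $\cK$, then $\cI_f(h_\alpha^*\chi)\gg2^{-d|\alpha|}$. These sets cover $\cK$ and have diameters $\ll2^{-|\alpha|}$. Hence $\cH^{d-\delta}(\cK)=0$.\qed

\subsubsection{Proof of Theorem \ref{Main}}
A parametric set $\cP$ of full measure contains a $\sigma$-compact set of full measure. The points equivalent to a point of the latter form a $\sigma$-compact parametric subset of $\cP$. Apply Theorem \ref{Hausdorff}(a), with $\delta=0$, to the complement of this subset.\qed

\subsection{The divergence aspect}
We prove Theorem \ref{Hausdorff}(b). By the slicing inequality \cite[Theorem 7.7]{Mat95}, it suffices to show that each curve $x_1\mapsto f(x_1,x')$ meets $\cP$ in a set of dimension at least $1-\delta$. So let $d=1$. Choose a compact set $\cK\subseteq\cP\cap\cU$ with $\cH^{n-\delta}(\cK)>0$.

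We define another system of height $T$. Only the states of level $T$ are terminal, and they have $F_s(y)=V(s)\chi(3y)$. At lower levels choose $q_s\in[0,2^\delta]$ so that
\begin{equation}\label{Balance}
V(s)=2^{-n}q_s\sum_bV(s_b).
\end{equation}
Again $\int F_s\asymp V(s)$, and the size is $O(1)$. All the $F_s$ and $F_s^{(\ell)}$ are supported in $\frac32\cU$.

By \eqref{Large}, the integrals $\int\cI_{f+z}(F_\emptyset)\,dz$ are bounded below. By Lemma \ref{Trace}(c) and the Arzel\`a--Ascoli theorem, there are a \emph{rational} $z$ and $a>0$ such that $\cI_{f+z}(F_\emptyset)\ge a$ for infinitely many $T$. Since $\cP+z=\cP$, we may replace $f$ by $f+z$. Thus
\begin{equation}\label{Mass}
M(\emptyset)\ge a\quad\text{for infinitely many }T.
\end{equation}
It remains to show that this mass is well spread. Call a node $\alpha$ of level $i$ \emph{heavy} if $M(\alpha)>2^{(\delta+2\eps-1)i}$.

\begin{lem}\label{Heavy}
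The sum of $M(\alpha)$ over the heavy nodes of level $i$ is $\ll2^{-c\eps i}$, uniformly in $T\ge i$.
\end{lem}

\begin{proof}
For a state $s$ of level $i$ and an integer $\ell$ with $\eps i<\ell\le\vartheta i$, put
$$
\varphi_{s,\ell}=F_s^{(\ell)}-F_s^{(\ell-1)},\qquad W_{s,\ell}(y,e)=\chi(y)\,|\cR\varphi_{s,\ell}(y,e)|^2.
$$
Suppose that $s(\alpha)=s$ and $\widetilde M(\alpha)\ne0$. The curve $h_\alpha\circ f$ spends time $\gg2^{-i}$ in $2\cU$. Inside $2\cU$ it stays within $O(2^{-i})$ of each of its tangent lines $(y,e)$ there. Since $\|\widetilde F_s\|_\Lip\ll2^i$, each such line satisfies
$$
\widetilde M(\alpha)\ll w_\alpha2^{-i}\big(1+\cR\widetilde F_s(y,e)\big)\ll w_\alpha2^{-i}\Big(2^{\eps i}+\sum_\ell|\cR\varphi_{s,\ell}(y,e)|^2\Big).
$$
In the last step we bounded $F_s^{(\lfloor\eps i\rfloor)}$ by \eqref{Frostman} and used $|x|\le1+x^2$. Averaging over the tangent lines gives
\begin{equation}\label{Split}
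\widetilde M(\alpha)\ll2^{(\delta+\eps-1)i}+\sum_\ell w_\alpha\cI_f(h_\alpha^*W_{s,\ell}).
\end{equation}
We claim that
\begin{equation}\label{Energy}
S_\ell:=\sum_{|\alpha|=i}w_\alpha\cI_f(h_\alpha^*W_{s(\alpha),\ell})\ll2^{-\ell/(2n+4)}.
\end{equation}

We have $\widehat\varphi_{s,\ell}(\xi)\ll V(s)2^{-\ell}(1+|\xi|)$, and $\|\varphi_{s,\ell}\|_2^2\ll V(s)2^{\gamma\ell}$ by \eqref{Frostman}. So \eqref{Xray} gives the first of the following bounds, and the smoothing gives the second:
$$
\iint W_{s,\ell}\ll2^{-\ell/(n+2)}V(s),\qquad\|W_{s,\ell}\|_\Lip\ll2^{(2n+1)\ell}V(s).
$$
Take the $W_{s,\ell}$ as the terminal fields of a system of height $i$, keeping the weights $q_s$ at lower levels. By \eqref{Balance} and Lemma \ref{Tree}(a), this system has size $\ll2^{(2n+1)\ell}$, and all its fields have integral $\ll2^{-\ell/(n+2)}$. Its masses at any level $j\le i$ add up to $S_\ell$. Hence Lemma \ref{Trace}(b) gives
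$$
S_\ell\ll2^{O(\gamma j)}2^{-\ell/(n+2)}+2^{(2n+1)\ell-c_2j}\qquad(j\le i).
$$
Take $j=\lceil(2n+2)\ell/c_2\rceil$. If $j\le i$, we obtain \eqref{Energy}, provided that $\gamma$ is small in terms of $n$. If $j>i$, apply Lemma \ref{Lines} directly at level $i$. Since $(2n+2)\ell\le c_1i$, it gives
$$
S_\ell\ll2^{O(\gamma j)}\big(2^{-\ell/(n+2)}+2^{-\ell}\big),
$$
and \eqref{Energy} follows again.

For a heavy node of large level, the first term in \eqref{Split} contributes less than $M(\alpha)/2$. The lemma now follows from Lemma \ref{Trace}(a), \eqref{Split} and \eqref{Energy}.
\end{proof}

Choose $i_0$ so that the heavy nodes of all levels $i\ge i_0$ have total mass at most $a/2$. For $T$ as in \eqref{Mass}, let $\mu_T$ be the measure on $[0,1]$ with density
$$
\sum_\beta w_\beta F_{s(\beta)}\big(h_\beta(f(x))\big),
$$
where $\beta$ runs over the nodes of level $T$ with no heavy ancestor of level at least $i_0$. Its total mass is bounded and is at least $a/2$. By Lemma \ref{Tree}(b), an interval of length $2^{-i}$, with $i_0\le i\le T$, has $\mu_T$-measure $\ll2^{(\delta+3\eps-1)i}$.

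Let $\mu$ be a weak limit of the $\mu_T$. Only live nodes contribute, so by \eqref{Live} the measure $\mu$ is supported on $f^{-1}(\cP)$. The mass distribution principle gives $\dim f^{-1}(\cP)\ge1-\delta-3\eps$. Since $\eps$ is arbitrary and $\gamma$ does not depend on it, the proof of Theorem \ref{Hausdorff} is complete.\qed

\section{Further questions}
The results above leave several natural problems open.

\begin{prob}
Classify the affine subspaces that satisfy the conclusion of Theorem \ref{Main}. Under Huang's condition that the defining matrix has exponent less than $n$, is approximation by the number field examples of \cite{SY24} the only obstruction?
\end{prob}

\begin{prob}
Our $\delta_n$ is very small. Find the largest value for which Corollary \ref{Dimension} holds.
\end{prob}

\begin{prob}
For $\delta>0$, can the conclusion of Theorem \ref{Hausdorff}(b) be strengthened to $\cH^{d-\delta}(\cP\cap\cM)>0$?
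\end{prob}

\begin{prob}
Prove analogues of Theorem \ref{Main} for weighted, multiplicative and inhomogeneous approximation, and for the self-similar measures of \cite{BHZ26}.
\end{prob}

\begin{thebibliography}{BBKM02}

\bibitem[BHZ26]{BHZ26} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}. J. Amer. Math. Soc. 39 (2026), 587--623.

\bibitem[Ber02]{Ber02} V. Beresnevich, \emph{A Groshev type theorem for convergence on manifolds}. Acta Math. Hungar. 94 (2002), 99--130.

\bibitem[Ber12]{Ber12} V. Beresnevich, \emph{Rational points near manifolds and metric Diophantine approximation}. Ann. of Math. (2) 175 (2012), 187--235.

\bibitem[Ber15]{Ber15} V. Beresnevich, \emph{Badly approximable points on manifolds}. Invent. Math. 202 (2015), 1199--1240.

\bibitem[BBKM02]{BBKM02} V. Beresnevich, V. Bernik, D. Kleinbock and G. Margulis, \emph{Metric Diophantine approximation: the Khintchine--Groshev theorem for nondegenerate manifolds}. Mosc. Math. J. 2 (2002), 203--225.

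\bibitem[BD25]{BD25} V. Beresnevich and S. Datta, \emph{Rational points near manifolds and Khintchine theorem}. arXiv:2505.01227.

\bibitem[BY23]{BY23} V. Beresnevich and L. Yang, \emph{Khintchine's theorem and Diophantine approximation on manifolds}. Acta Math. 231 (2023), 1--30.

\bibitem[BKM01]{BKM01} V. Bernik, D. Kleinbock and G. Margulis, \emph{Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions}. Int. Math. Res. Not. 2001, 453--486.

\bibitem[DFSU24]{DFSU24} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}. Adv. Math. 437 (2024); arXiv:1901.06602.

\bibitem[Dru83]{Dru83} S. W. Drury, \emph{$L^p$ estimates for the X-ray transform}. Illinois J. Math. 27 (1983), 125--129.

\bibitem[Hua18]{Hua18} J.-J. Huang, \emph{Hausdorff theory of dual approximation on planar curves}. J. Reine Angew. Math. 740 (2018), 63--76.

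\bibitem[Hua24]{Hua24} J.-J. Huang, \emph{Extremal affine subspaces and Khintchine--Jarn\'ik type theorems}. Geom. Funct. Anal. 34 (2024), 113--163.

\bibitem[HSS21]{HSS21} M. Hussain, J. Schleischitz and D. Simmons, \emph{The generalised Baker--Schmidt problem on hypersurfaces}. Int. Math. Res. Not. 2021; arXiv:1803.02314.

\bibitem[Kle02]{Kle02} D. Kleinbock, \emph{Some applications of homogeneous dynamics to number theory}. arXiv:math/0210301.

\bibitem[KM96]{KM96} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}. Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

\bibitem[KM98]{KM98} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}. Ann. of Math. (2) 148 (1998), 339--360.

\bibitem[LMW26]{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}. Ann. of Math. (2) 204 (2026); arXiv:2211.11099.

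\bibitem[Mat95]{Mat95} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem[Roy15]{Roy15} D. Roy, \emph{On Schmidt and Summerer parametric geometry of numbers}. Ann. of Math. (2) 182 (2015), 739--786.

\bibitem[SS13]{SS13} W. M. Schmidt and L. Summerer, \emph{Diophantine approximation and parametric geometry of numbers}. Monatsh. Math. 169 (2013), 51--104.

\bibitem[Sha09]{Sha09} N. Shah, \emph{Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation}. Invent. Math. 177 (2009), 509--532.

\bibitem[SY24]{SY24} N. Shah and P. Yang, \emph{Equidistribution of expanding degenerate manifolds in the space of lattices}. Proc. Lond. Math. Soc. (2024); arXiv:2112.13952.

\bibitem[Yan25]{Yan25} L. Yang, \emph{Effective version of Ratner's equidistribution theorem for $\mathrm{SL}(3,\R)$}. Ann. of Math. (2) 202 (2025); arXiv:2208.02525.

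\end{thebibliography}
\end{document}
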